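\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Coro}[Thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\one}{\mathbf 1}

\title{On a maximum principle for percolation\\ and hyperscaling in dimensions at most six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Bernoulli bond percolation on an arbitrary graph and prove that connection probabilities obey a maximum principle, up to a power of a logarithm. Equivalently, the Simon--Lieb inequality becomes two-sided once its boundary weights are replaced by a harmonic measure. Our main application concerns critical percolation on $\Z^4$ and $\Z^5$. At every scale and up to logarithmic factors, the two-point function is the square of the one-arm probability, and the latter is quasi-multiplicative. The same holds on $\Z^6$ up to subpolynomial factors. We also obtain approximate forms of the Messager--Miracle-Sol\'e and bunkbed inequalities.
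\end{abstract}

\section{Introduction}

The Simon--Lieb inequality bounds a connection probability by a sum over the boundary of a domain. For the Green function of a random walk the corresponding statement is an identity, and most of potential theory follows from it. Panis and Schapira \cite{PS} recently showed that part of this picture survives for percolation. Assuming that $d>6$ and that the critical two-point function is of order $|x|^{2-d}$, they reversed the inequality up to a constant and deduced that the quantity $\varphi_{p_c}(S)$ of \cite{DT} is bounded. Further high-dimensional developments are in \cite{AS,Sch}.

Here we prove a reversal which needs no assumption on the graph. We then use it below the upper critical dimension, where the two-point function is not known in advance.

Let $G$ be a connected, locally finite graph with at least one edge. Each edge $e$ is open with probability $p_e\in(0,1]$, independently. For vertices or sets $X,Y$ we write
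\[
\tau(X,Y):=\P[X\lr Y],\qquad \tau_U(X,Y):=\P[X\lr Y\text{ in }U].
\]
On $\Z^d$ we always consider the nearest-neighbour model at $p=p_c$, and we set
\[
\tau_n:=\max_{|x|\ge n}\tau(0,x),\qquad \theta_n:=\P[0\lr\partial\Lambda_n].
\]

\paragraph{Notations.} The cluster of $X$ is $\cC(X)$. For a set $S$, let $\partial S$ be the set of vertices of $S$ with a neighbour outside $S$, and let $\|S\|:=\sum_{x\in S}(1+\deg x)$. On $\Z^d$, $|\cdot|$ is the $\ell^\infty$ norm, $\Lambda_n(z)$ is the ball of radius $n$ around $z$, and $\Lambda_n:=\Lambda_n(0)$. We use the FKG and BK inequalities freely, see \cite{Gri}.

\subsection{A maximum principle and a two-sided Simon--Lieb inequality}

Let $T$ be a set of vertices, possibly random but independent of the percolation. Let $\nu\neq0$ be a measure on the vertices, of mass at most one. We compare the functions
\begin{equation}\label{eq:hu}
h(v):=\P[v\lr T],\qquad u(v):=\sum_x\nu(x)\tau(v,x).
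\end{equation}

\begin{Thm}[Maximum principle]\label{thm:MP}
There is a universal constant $C$ such that the following holds. Let $S$ be a finite set containing $o$ and disjoint from $T$. If $h\le m\,u$ on $\partial S$, then
\[
h(o)\le C\log^5\Big(\frac{\|S\|}{u(o)}\Big)\,m\,u(o).
\]
\end{Thm}

By duality, this gives boundary weights which work in both directions.

\begin{Coro}[Two-sided Simon--Lieb inequality]\label{cor:SL}
Let $S$ be a finite set containing $o$, and let $\varepsilon\in(0,1)$. There exists $H:\partial S\to[0,\infty)$ such that
\begin{align}
\tau(o,x)&\ge\sum_{v\in\partial S}H(v)\tau(v,x)&&\text{for every $x$ with $\tau(o,x)\ge\varepsilon$,}\label{eq:SLa}\\
\tau(o,T)&\le C\log^5(\|S\|/\varepsilon)\sum_{v\in\partial S}H(v)\tau(v,T)&&\text{for every $T\subset S^c$.}\label{eq:SLb}
\end{align}
\end{Coro}

The bunkbed conjecture was disproved by Gladkov, Pak and Zimin \cite{GPZ}. Theorem~\ref{thm:MP} limits how badly it can fail.

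\begin{Coro}\label{cor:bunk}
Consider a finite connected bunkbed graph with edge set $E$ and the same probabilities in its two layers. If $a,b$ lie in one layer and $b'$ is the copy of $b$ in the other, then
$\tau(a,b')\le C\log^5\big(2|E|/\tau(a,b)\big)\,\tau(a,b)$.
\end{Coro}

\subsection{Regularity of the critical two-point function}

For the Ising model, the inequalities of Messager and Miracle-Sol\'e \cite{MMS} show that the two-point function is essentially a decreasing function of the distance. The maximum principle provides a substitute for percolation.

\begin{Thm}\label{thm:reg}
Let $d\ge3$. There exists $C$ such that, for all $n\ge3$, $x\in\Lambda_n$ and $1\le k\le n$,
\[
\tau(0,x)\ge(\log n)^{-C}\tau_n,\qquad \tau_n\ge(\log n)^{-C}(k/n)^{d-1}\tau_k .
\]
\end{Thm}

In particular $\tau(0,x)\ge n^{1-d}(\log n)^{-C}$ throughout $\Lambda_n$, to be compared with the bound $cn^{-d^2}$ of van den Berg and Don \cite{BD} for site percolation. Moreover, if $0\in S\subset\Lambda_n$ and $\varepsilon$ is a suitable power of $n$, the total mass of $H$ lies between $(\log n)^{-C}$ and $(\log n)^C$, as one sees by testing at a point of norm $2n$. This is a counterpart, valid for every $d\geq 3$, of the boundedness of $\varphi_{p_c}(S)$ in \cite{PS}.

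\subsection{Hyperscaling}

For $d<6$, it is predicted that two arms of length $n$ at distance $n$ are connected with probability of order one, so that $\tau_n\asymp\theta_n^2$. In the mean-field regime this fails by a factor $n^{d-6}$ \cite{KN}. The prediction is classical in the plane, see \cite{Kes}. In higher dimensions, Chayes and Chayes \cite{CC} and Tasaki \cite{Tas} obtained one-sided relations between exponents. Borgs, Chayes, Kesten and Spencer \cite{BCKS} derived hyperscaling from unproved postulates on crossings, and Hutchcroft \cite{Hut} treated long-range models. Very recently, Guo, Li and Zeng \cite{GLZ} obtained $\tau_n\asymp\theta_n^2$ and quasi-multiplicativity on $\Z^3$, using an annulus estimate from a companion paper in preparation. We know of no unconditional result of this kind for the nearest-neighbour model with $d=4,5,6$.

\begin{Thm}\label{thm:main}
Let $3\le d\le6$. There exists $C$ such that the following holds with
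\[
\mathcal E(n):=\begin{cases}(\log n)^C&\text{if }d\le5,\\ \exp\big(C\sqrt{\log n\log\log n}\,\big)&\text{if }d=6.\end{cases}
\]
For all $n\ge3$, all $x$ with $|x|=n$, and all $1\le k\le n$,
\begin{gather}
\mathcal E(n)^{-1}\theta_n^2\le\tau(0,x)\le\mathcal E(n)\,\theta_n^2,\label{eq:hyp}\\
\frac{\theta_n}{\theta_k}\le\P[\Lambda_k\lr\partial\Lambda_n]\le\mathcal E(n)\frac{\theta_n}{\theta_k},\label{eq:QM}\\
\theta_n\ge\mathcal E(n)^{-1}(k/n)^{d/3}\theta_k.\label{eq:d3}
\end{gather}
\end{Thm}

Thus, for $3\le d\le6$, if one of the exponents in $\tau(0,x)=|x|^{2-d-\eta+o(1)}$ and $\theta_n=n^{-1/\rho+o(1)}$ exists, so does the other, and $\rho\,(d-2+\eta)=2$. For $d=3$ the estimates \eqref{eq:hyp} and \eqref{eq:QM} are weaker than those of \cite{GLZ}. We have not been able to remove the logarithms. In particular, we do not prove that the crossing probability of an annulus of fixed aspect ratio stays away from one.

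\subsection{Strategy of proofs}

We explore the cluster of $o$ by a depth-first search in random order, and call the branch leading to a target its \emph{line}. This path was used by Feng \cite{Feng}, whose work follows the resolution of a conjecture of Kozma and Nitzan \cite{KNi}. He showed that the real cluster of the line hits a given set about as often as its cluster in an independent configuration.

If two random walks, from $o$ to $T$ and from $v$ to $x$, intersect, their tails can be exchanged. Lemma~\ref{lem:cross} is a percolation version of this fact. It says that the line from $o$ to $T$ rarely meets an independent cluster joining $v$ to $x$ when $\tau(o,x)\tau(v,T)\ll\tau(o,T)\tau(v,x)$. If Theorem~\ref{thm:MP} failed, this condition would hold all along the line, for every $v\in\partial S$. An exponential moment bound then shows that the line cannot reach $\partial S$, which is absurd.

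Theorem~\ref{thm:main} is organised around
\[
\chi_n:=n^d\tau_n,\qquad \nabla_n:=n^{2d}\tau_n^3,\qquad \nabla_n^*:=\max_{1\le k\le n}\nabla_k ,
\]
where $\nabla_n$ is the contribution of scale $n$ to the triangle diagram. We prove two estimates, valid for all $d\ge3$. The first bounds the one-arm probability by $\sqrt{\nabla_n^*}/\chi_n$, which is $\sqrt{\tau_n}$ if $\nabla_n=\nabla_n^*$. The second says that $\chi$ grows at least quadratically as long as $\nabla_n\ll\nabla_n^*$. Its proof rebuilds the two-point function from two half-space arms, as in \cite{DP} and \cite[Section~5]{PS}, but with boxes in the role of vertices. Quadratic growth makes $\nabla_n$ grow at least like $n^{6-d}$. Hence, for $d\le6$, it never falls far below $\nabla_n^*$.

\paragraph{Organisation of the paper.} Section~\ref{sec:line} studies the line, and Section~\ref{sec:MP} proves Theorem~\ref{thm:MP} and its corollaries. Theorem~\ref{thm:reg} is proved in Section~\ref{sec:reg}. Sections~\ref{sec:arm} and~\ref{sec:weak} contain the two estimates above, and Section~\ref{sec:end} combines them.

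\section{The depth-first line}\label{sec:line}

In Sections~\ref{sec:line} and~\ref{sec:MP} the graph is finite, unless stated otherwise.

\subsection{Three inputs}

Let $X$ and $R\neq\emptyset$ be sets of vertices. Colour $R$ red, and colour the vertices of $X\setminus R$ red or blue by fair coins. Let $\widehat\P_{X,R}$ be the joint law of the colours and the percolation, conditioned on no open path joining the two colours.

\begin{enumerate}
\item[(I1)] \cite[Proposition~1]{Feng}. For every vertex $x$, $\widehat\P_{X,R}[x\not\lr X]\le\P[x\not\lr X]^{1/3}$. Hence $\widehat\P_{X,R}[x\lr X]\ge\frac13\tau(x,X)$.
\item[(I2)] \cite[Theorem~2.1]{BHK}. Conditionally on $X\not\lr Y$, two functions which are increasing in the open cluster of $X$ and decreasing in that of $Y$ are positively correlated.
\item[(I3)] \cite{Gla}. For all vertices $a,b,c$, $\ \P[a\lr b,\,a\lr c]^2\le8\tau(a,b)\tau(b,c)\tau(a,c)$.
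\end{enumerate}

We need (I3) with $c$ replaced by a set $X$. If $\tau(a,X)\tau(b,X)\ge\tau(a,b)$, it is trivial. Otherwise, by the BK inequality, contracting $X$ at most doubles $\tau(a,b)$. So it holds with the constant $16$. Put
\[
u(X):=\sum_x\nu(x)\tau(X,x),\qquad \fa_v(X):=\sum_x\nu(x)\P[v\lr x,\,v\lr X].
\]
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:Gl}
\fa_v(X)\le4\sqrt{u(v)\,u(X)\,\tau(v,X)}.
\end{equation}

\subsection{The law of the line}

As in \cite{Feng}, we reduce to degrees at most three. Replace each vertex $x$ by a path of $1+\deg x$ vertices whose edges are open with probability one. Attach the original edges at $x$ to distinct vertices of this path, leaving one endpoint free, and identify $x$ with that endpoint. A set is replaced by the union of the corresponding paths. Connection probabilities are unchanged, and the original vertices are now leaves. On $\Z^d$ we do this in a translation invariant way.

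Let $o$ have degree at most two, and explore $\cC:=\cC(o)$ by depth-first search. On arrival at a new vertex, a fair coin orders its remaining edges, of which there are at most two. They are treated in turn: if the other endpoint is unvisited the edge is revealed, and if it is open the search moves there. When all edges of a vertex have been treated, the search steps back.

The \emph{line} $\Gamma_T$ is the branch of the search tree from $o$ to the first visited vertex of $T$. Every event or random variable involving $\Gamma_T$ is understood to be restricted to $\{o\lr T\}$. In an expression such as $\tau(v,\Gamma_T)$, the line is treated as a fixed set of vertices.

For a self-avoiding path $\gamma=(z_0,\dots,z_s)$ from $o$, let $\gamma^-:=\{z_0,\dots,z_{s-1}\}$, and write $\Gamma\succeq\gamma$ if $\gamma$ is a prefix of $\Gamma$. Let $\mathsf S_\gamma$ be the event that $\gamma$ is a branch of the tree. On this event, let $V_\gamma$ be the set of vertices visited before $z_s$, and let $\cF_\gamma$ be the information available on arrival at $z_s$. The search has the following \emph{Markov property}: given $\cF_\gamma$, the subtree of $z_s$ is produced by a fresh search from $z_s$ in $V_\gamma^c$.

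The next lemma rests on the colouring description of \cite[Section~2]{Feng}.

\begin{Lem}\label{lem:line}
\begin{enumerate}
\item[(a)] Given $\Gamma_T=\gamma$, the configuration off $\gamma$ is stochastically dominated by $\P$, and $\frac13\tau(x,\gamma)\le\P[x\in\cC\mid\Gamma_T=\gamma]\le\tau(x,\gamma)$ for every $x$.
\item[(b)] If $g\ge0$ is decreasing and $x\notin\gamma^-$, then
\[
\E\big[g(V_\gamma)\one\{x\in\cC\setminus V_\gamma\};\mathsf S_\gamma\big]\ge\tfrac16\tau(x,\gamma)\,\E[g(V_\gamma);\mathsf S_\gamma].
\]
\item[(c)] If $o,y$ are leaves, the line from $y$ to $o$ has the law of the reversal of the line from $o$ to $y$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $G'$ be the graph without the edges of $\gamma$. Each $z_i\in\gamma^-$ has at most one edge in $G'$. Call $z_i$ \emph{eager} if its coin puts this edge first. The search from an eager vertex visits its $G'$-cluster before using the next edge of $\gamma$. By induction along $\gamma$, the event $\mathsf S_\gamma$ therefore occurs if and only if $\gamma$ is open and no eager vertex is connected in $G'$ to a later vertex of $\gamma$. In that case $V_\gamma$ is the union of $\gamma^-$ and the $G'$-clusters of the eager vertices.

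Consider a $G'$-cluster containing $k\ge1$ vertices of $\gamma^-$. If it contains $z_s$, it satisfies the condition with probability $2^{-k}$ and is not explored. If not, it satisfies the condition with probability $2^{1-k}$, and is then explored with probability $\frac12$ (for an isolated vertex this makes no difference). These are also the probabilities that the cluster is monochromatic, and then blue, when $z_s$ is red. Hence, given $\mathsf S_\gamma$, the configuration on $G'$ has law $\widehat\P_{\gamma,\{z_s\}}$, and $V_\gamma$ may be realised as the union of $\gamma^-$ and the blue clusters. The resulting formula for $\P[\mathsf S_\gamma]$ is invariant under reversal when both endpoints are leaves, which proves (c).

To obtain $\{\Gamma_T=\gamma\}$ we further condition on $V_\gamma\cap T=\emptyset$, which gives $\widehat\P_{\gamma,T}$. Its density is proportional to $2^b$, where $b$ counts the clusters meeting $\gamma$ but not $T$. Since $b$ is decreasing, (a) follows from the FKG inequality and (I1).

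For (b), the event $\{x\in\cC\setminus V_\gamma\}$ says that $x$ lies in a red cluster. By (I1), it has probability at least $\frac16\tau(x,\gamma)$. To see that it is positively correlated with $g(V_\gamma)$, join each vertex of $\gamma^-$ to two new vertices $r^*,b^*$ by edges of probability $q$, and apply (I2) under $\{z_s,r^*\}\not\lr b^*$. As $q\uparrow1$, each vertex of $\gamma^-$ is attached to exactly one of $r^*,b^*$, and we recover $\widehat\P_{\gamma,\{z_s\}}$.
\end{proof}

By (a), given a line $\Gamma\succeq\gamma$, the set $V_\gamma$ is dominated by the cluster of $\gamma^-$ in an independent configuration. Conditioning on that cluster, we get
\begin{equation}\label{eq:dom}
\tau(v,\Gamma)-\tau(v,\gamma^-)\le\E\big[\tau_{V_\gamma^c}(v,\Gamma)\mid\Gamma\big],\qquad
\fa_v(\Gamma)-\fa_v(\gamma^-)\le\E\big[\fa_v^{V_\gamma^c}(\Gamma)\mid\Gamma\big],
\end{equation}
where $\fa^U_v$ is computed in the graph induced by $U$.

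\subsection{A switching identity}

Let $x_0,x_1,\dots$ be the vertices in order of visit, and let $\cF_t$ be the information available on arrival at $x_t$. If $v,y\in\cC$, let $v\wedge y$ be the index of the last common vertex of $\Gamma_v$ and $\Gamma_y$. The identity below plays the role of the switching lemma for the Ising model. The first inequality in \eqref{eq:R} is close in spirit to the argument of \cite{Gla}.

\begin{Lem}\label{lem:switch}
Let $F$ be a random variable vanishing unless $v\in\cC$, and let $M_t:=\E[F\mid\cF_t]$. Then
\begin{equation}\label{eq:switch}
\E[F]\,\tau(v,y)=\E[M_{v\wedge y};\,v,y\in\cC].
\end{equation}
Moreover,
\begin{gather}
\tfrac1{72}\E[\tau(v,\Gamma_y)^2]\le\tau(o,v)\tau(v,y)\le\E[\tau(v,\Gamma_y)^2],\label{eq:R}\\
\E\big[(\tau(v,\Gamma_y)-\tau(v,\gamma^-))^2;\Gamma_y\succeq\gamma\big]\le72\,\P[\Gamma_v\succeq\gamma]\,\tau(v,y).\label{eq:R2}
\end{gather}
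\end{Lem}

\begin{proof}
Let $U_t:=\{x_0,\dots,x_{t-1}\}^c$ and $q_t:=\tau_{U_t}(v,y)$. The edges inside $U_t$ are unrevealed at time $t$. Thus $q_t-q_{t+1}$ is the probability, given $\cF_t$, that $v\lr y$ in $U_t$ but not in $U_{t+1}$. This is the event $\{v,y\in\cC,\ v\wedge y=t\}$. On $\{v\in\cC\}$ the sequence $q_t$ decreases from $\tau(v,y)$ to $0$. Hence
$\E[F]\tau(v,y)=\E\sum_tM_t(q_t-q_{t+1})$, which is \eqref{eq:switch}.

Take $F=\one\{v\in\cC\}$. An unvisited vertex lies in $\cC$ only if unrevealed edges join it to the current branch. So $M_{v\wedge y}\le\tau(v,\Gamma_y)$, and Lemma~\ref{lem:line}(a) gives the upper bound in \eqref{eq:R}.

For the lower bound, work on $\{\Gamma_y=\gamma\}=\mathsf S_\gamma$. If $v\in\gamma$, then $M_{v\wedge y}=1$. Otherwise, let $p_i$ be the probability, given $\cF_\gamma$, that $v\in\cC\setminus V_\gamma$ and that $\Gamma_v$ leaves $\gamma$ at $z_i$. Edges unrevealed on arrival at $y$ were unrevealed on arrival at $z_i$, so the value of $M$ on arrival at $z_i$ is at least $\sum_{j\le i}p_j$. Therefore
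\[
\E[M_{v\wedge y}\one\{v\in\cC\}\mid\cF_\gamma]\ge\tfrac12\Big(\sum_ip_i\Big)^2 .
\]
By Lemma~\ref{lem:line}(b), $\E[\sum_ip_i\mid\mathsf S_\gamma]\ge\frac16\tau(v,\gamma)$, and we conclude by Jensen's inequality. Finally, \eqref{eq:R2} follows from \eqref{eq:dom}, Jensen's inequality, and \eqref{eq:R} applied in $V_\gamma^c$.
\end{proof}

\begin{Lem}\label{lem:tail}
Let $f\ge0$ have support $W$ and satisfy $\sum_w\tau(v,w)f(w)\le1$ for all $v\in W$. For every vertex $y$ and every integer $i\ge1$,
\[
\P\Big[\sum_vf(v)\tau(v,\Gamma_y)^2>(18i)^2\Big]\le2^{-i}(1+|W|).
\]
\end{Lem}

\begin{proof}
Let $\|\cdot\|$ be the norm of $\ell^2(f)$ and put $\mu:=f+\delta_y$. Sample $\Gamma$ from the normalisation of $\sum_x\mu(x)\P[\Gamma_x\in\cdot\,]$, a measure of mass at most $1+|W|$. Summing \eqref{eq:R2} shows that, given $\Gamma\succeq\gamma$, the mean of $\|\tau(\cdot,\Gamma)-\tau(\cdot,\gamma^-)\|^2$ is at most $144$. Let $\gamma_0:=(o)$, and let $\gamma_{i+1}\succeq\gamma_i$ be the shortest prefix of $\Gamma$ with $\|\tau(\cdot,\gamma_{i+1})-\tau(\cdot,\gamma_i^-)\|>18$. Given $\gamma_i$, it exists with probability at most $\frac12$. If $\gamma_i$ does not exist, then $\|\tau(\cdot,\Gamma)\|\le18i$.
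\end{proof}

\section{Proof of the maximum principle}\label{sec:MP}

We keep the notation \eqref{eq:hu}, and begin with the exchange of tails.

\begin{Lem}\label{lem:cross}
If $T$ is deterministic, then for every $v$,
\[
\E[\fa_v(\Gamma_T)]\le C\log^{3/2}\big(e^3/u(o)\big)\sqrt{u(o)h(o)u(v)h(v)}.
\]
\end{Lem}

\begin{proof}
If $u(o)=0$, the left-hand side vanishes. Otherwise write $\Gamma=\Gamma_T$, $\ell_0:=\log(e^3/u(o))$ and $\lambda_j:=2^ju(o)$ for $j\ge0$. Let $\cS_j$ be the family of minimal paths $\gamma$ from $o$ with $u(\gamma)\ge\lambda_j$. It is empty except for $O(\ell_0)$ values of $j$. Set $P_j:=\gamma^-$ if $\Gamma\succeq\gamma\in\cS_j$, and $P_j:=\Gamma$ if there is no such prefix. Then $P_0=\emptyset$ and $u(P_j)<\lambda_j$. Condition on the cluster of $P_j$ in an independent configuration, and apply \eqref{eq:Gl} in its complement. With Jensen's inequality, this gives
\begin{equation}\label{eq:block}
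\fa_v(P_{j+1})-\fa_v(P_j)\le4\sqrt{2\lambda_j\,u(v)\,\Delta_j},\qquad\Delta_j:=\tau(v,\Gamma)-\tau(v,P_j).
\end{equation}

For a path $\gamma$ ending at $z$, consider the decreasing function
\[
g_\gamma(V):=\one\{V\cap T=\emptyset\}\,\P[z\lr v\text{ and }z\lr T\text{ in }V^c].
\]
Let $Y_t:=\E[\nu(\cC)\mid\cF_t]$, and let $Y_\gamma$ be its value on arrival at $z$. Use \eqref{eq:dom} and Lemma~\ref{lem:line}(a) in $V_\gamma^c$, and then Lemma~\ref{lem:line}(b) summed against $\nu$. We obtain
\[
\lambda_j\E[\Delta_j]\le3\sum_{\gamma\in\cS_j}u(\gamma)\E[g_\gamma(V_\gamma);\mathsf S_\gamma]\le18\sum_{\gamma\in\cS_j}\E[Y_\gamma\,g_\gamma(V_\gamma);\mathsf S_\gamma].
\]
Now $g_\gamma(V_\gamma)$ is the probability, given $\cF_\gamma$, that both $\Gamma_T$ and $\Gamma_v$ extend $\gamma$. These events are disjoint as $\gamma$ ranges over $\cS_j$. Fix $\lambda>0$, and let $\sigma$ be the first time at which $Y_t\ge\lambda$. If one of these events occurs with $Y_\gamma\ge\lambda$, then $\sigma$ is finite and $v\lr T$ outside $\{x_0,\dots,x_{\sigma-1}\}$. By Doob's inequality, this has probability at most $\min(1,u(o)/\lambda)\,h(v)$. Integrating over $\lambda\in(0,1]$ yields
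\[
\lambda_j\E[\Delta_j]\le18\,\ell_0\,u(o)h(v).
\]
Since $\E[\sqrt{\Delta_j}]\le\sqrt{h(o)\E[\Delta_j]}$, summing \eqref{eq:block} over $j$ completes the proof.
\end{proof}

We will need a pathwise form of Theorem~\ref{thm:MP}. A family of paths from $o$ is \emph{prefix-free} if none of them extends another. For such a family, or for a single path, put
\[
\mathsf h(\cS):=\sum_{\gamma\in\cS}\P[\Gamma_T\succeq\gamma],\qquad
\mathsf u(\cS):=\sum_{\gamma\in\cS}\sum_x\nu(x)\P[\Gamma_x\succeq\gamma].
\]

\begin{Prop}\label{prop:path}
Let $A\subset D$ be finite sets, $\varepsilon\in(0,\frac12]$ and $\ell:=\log(|D|/\varepsilon)$. Let $\cS_0$ be prefix-free, and assume that
\begin{equation}\label{eq:hyppath}
h(v)\le m\,u(v)\quad\text{and}\quad\fa_v(\gamma^-)\le\tfrac12u(v)\qquad\text{for all }v\in A,\ \gamma\in\cS_0 .
\end{equation}
There is a prefix-free family $\cS$ of extensions of elements of $\cS_0$ such that:
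\begin{enumerate}
\item[(i)] $\mathsf h(\cS')\le C\ell^5m\,(\mathsf u(\cS')+\varepsilon)$ for every $\cS'\subset\cS$;
\item[(ii)] with probability at most $\varepsilon h(o)$, some prefix of $\Gamma_T$ stays in $D$, ends in $A$, and extends an element of $\cS_0$ but no element of $\cS$.
\end{enumerate}
In particular,
\begin{equation}\label{eq:path}
\P[\Gamma_T\text{ has a prefix in $\cS_0$, and reaches $A$ before leaving $D$}]\le C\ell^5m\,(\mathsf u(\cS_0)+\varepsilon)+\varepsilon h(o).
\end{equation}
\end{Prop}

The second condition in \eqref{eq:hyppath} is automatic for $\cS_0=\{(o)\}$. This is our choice whenever $\cS_0$ is not specified.

\begin{proof}
Let $\varepsilon_0:=\varepsilon/|D|$ and $\kappa:=(C'\ell^5m)^{-1}$, with $C'$ large. Among the paths in $D$ which extend an element of $\cS_0$, let $\cS$ consist of the minimal ones satisfying
\[
\kappa\,\mathsf h(\gamma)\le\mathsf u(\gamma)+\varepsilon_0\P[\mathsf S_\gamma].
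\]
The tree has at most $|D|$ branches ending in $D$, so (i) holds.

Call a path in $D$ \emph{free} if it extends an element of $\cS_0$ and no element of $\cS$. Fix $v\in A$ and a free path $\gamma$ ending at $z$. Let $u_\gamma$ and $h_\gamma$ be the values of $u(z)$ and $\tau(z,T)$ in $V_\gamma^c$. Apply \eqref{eq:dom}, and then Lemma~\ref{lem:cross} in $V_\gamma^c$ conditionally on $T$. The function $t\log^3(e^3/t)$ is increasing on $(0,1]$, so
\begin{align*}
\E[\fa_v(\Gamma_T)-\fa_v(\gamma^-);\Gamma_T\succeq\gamma]
&\le C\ell^{3/2}\,\E\Big[\sqrt{(u_\gamma+\varepsilon_0)h_\gamma\,u(v)\tau(v,T)};\ \mathsf S_\gamma,\,V_\gamma\cap T=\emptyset\Big]\\
&\le C\ell^{3/2}\sqrt{u(v)h(v)\,(\mathsf u(\gamma)+\varepsilon_0\P[\mathsf S_\gamma])\,\mathsf h(\gamma)}\ \le\ \vartheta\,\mathsf h(\gamma),
\end{align*}
where $\vartheta:=C\ell^{3/2}\sqrt{\kappa m}\,u(v)$. The second line uses the Cauchy--Schwarz inequality and the independence of $T$.

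Let $X$ be the sum of $\fa_v(\gamma)-\fa_v(\gamma^-)$ over the free prefixes $\gamma$ of $\Gamma_T$. We have shown that, given any free prefix, the sum of the terms from that prefix onwards has mean at most $\vartheta$. As in Khas'minskii's lemma, expand $X^k$, order the $k$ prefixes, and sum over the longest one first. This gives $\E[X^k]\le k!\,\vartheta^kh(o)$, whence
\[
\P[X\ge u(v)/2]\le2h(o)\,e^{-u(v)/(4\vartheta)}\le\varepsilon_0h(o)
\]
if $C'$ is large. If a free prefix ends at $v$, then $X\ge u(v)/2$ by \eqref{eq:hyppath}, because $\fa_v(\gamma)=u(v)$ when $v\in\gamma$. A union bound over $v\in A$ proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MP}]
By exhaustion we may assume that $G$ is finite. The line reaches $\partial S$ before leaving $S$. Apply \eqref{eq:path} with $D=S$, $A=\partial S$ and $\varepsilon=u(o)/2$. After the reduction of the degrees, $|D|=\|S\|$.
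\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SL}]
The constraint \eqref{eq:SLa} at $x=o$ confines $H$ to a compact set. It is therefore enough to satisfy finitely many constraints. Write $\Theta$ for the prefactor in \eqref{eq:SLb}. If there were no solution, Farkas' lemma would give weights $\nu(x),\mu(T)\ge0$ with
\[
\Theta\sum_T\mu(T)\tau(\cdot,T)\le\sum_x\nu(x)\tau(\cdot,x)\ \text{ on }\partial S,\qquad
\sum_T\mu(T)\tau(o,T)>\sum_x\nu(x)\tau(o,x).
\]
Neither $\mu$ nor $\nu$ can vanish. After normalising both, this contradicts Theorem~\ref{thm:MP}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bunk}]
Split each vertical edge $e$ into two edges of probability $\sqrt{p_e}$. Let $S$ consist of the layer of $a$ and the midpoints. By symmetry $\tau(\cdot,b')=\tau(\cdot,b)$ on $\partial S$, and Theorem~\ref{thm:MP} applies with $m=1$.
\end{proof}

\section{Regularity of the critical two-point function}\label{sec:reg}

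From now on we work on $\Z^d$ at $p_c$, with $d\ge3$. We use two further known facts: there exist $c,C,\alpha>0$ such that
\begin{equation}\label{eq:apriori}
\tau_n\ge cn^{1-d},\qquad\theta_n\le Cn^{-\alpha}.
\end{equation}
The first follows from $\varphi_{p_c}(\Lambda_n)\ge1$ \cite{Ham,DT}, and the second is \cite[Theorem~1]{Feng}. In particular all clusters are finite. Lemma~\ref{lem:line} and \eqref{eq:Gl} thus extend to subgraphs of $\Z^d$ by exhaustion, and the proofs of Sections~\ref{sec:line} and~\ref{sec:MP} apply unchanged.

Fix a large integer $N$ and put $L:=\log N$. We write $f\lessapprox g$ if $f\le L^Cg$ for some $C=C(d)$, and $f\approx g$ if also $g\lessapprox f$. A quantity is \emph{negligible} if it is $O(N^{-100d})$. Lines start in $\Lambda_{N^3}$. We always use Proposition~\ref{prop:path} with $D=\Lambda_{N^{C_0}}$ and $\varepsilon=N^{-C_0}$. By \eqref{eq:apriori}, we may choose $C_0$ so that the terms involving $\varepsilon$, and the probability of leaving $D$, are negligible.

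\begin{proof}[Proof of Theorem~\ref{thm:reg}]
We may assume that $n=N$ is large. Consider a hyperplane $\{z_i=c\}$ or $\{z_i-z_j=c\}$, with $c\in\Z$, which weakly separates $0$ from a point $y$. Let $\bar y$ be the mirror image of $y$. Every path from $0$ to $y$ has a vertex on the hyperplane, and there $\tau(\cdot,y)=\tau(\cdot,\bar y)$. By \eqref{eq:path},
\[
\tau(0,y)\lessapprox\tau(0,\bar y)+\text{negligible}.
\]
Let $|y|\ge\|x\|_1$. By symmetry, assume that $x$ and $y$ have non-negative coordinates and that $y_1=|y|$. With $d$ reflections of the first kind we move $y$ to within distance one of $\|x\|_1e_1$. The FKG inequality corrects the remaining error at constant cost. Reflections in $\{z_i-z_{i+1}=x_i\}$ for $i=1,\dots,d-1$ then lead to $x$. By \eqref{eq:apriori} the negligible errors can be absorbed, and
\begin{equation}\label{eq:MMS}
\tau(0,x)\gtrapprox\tau_{d|x|}.
\end{equation}

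Next, choose $O((n/k)^{d-1})$ points of $\partial\Lambda_n$ such that every point of $\partial\Lambda_n$ is within distance $k/d$ of one of them. Let $\nu$ be uniform on these points. By \eqref{eq:MMS}, $u\gtrapprox(k/n)^{d-1}\tau_k$ on $\partial\Lambda_n$, and $\tau_{dn}\lessapprox u(0)\le\tau_n$. Theorem~\ref{thm:MP} gives, for every $R>n$,
\[
\tau_R\le L^C\Big(\frac nk\Big)^{d-1}\frac{\tau_n}{\tau_k}\,\tau_{R-n}.
\]
Since $\tau_R$ does not decay exponentially, the factor in front of $\tau_{R-n}$ is at least one. This is the second claim. Together with \eqref{eq:MMS}, it implies the first.
\end{proof}

We will use the following consequences without comment, at scales bounded by a fixed power of $N$:
\[
\tau(0,x)\approx\tau_{|x|},\qquad\tau_{2n}\approx\tau_n,\qquad\sum_{x\in\Lambda_n}\tau(0,x)\approx\chi_n,\qquad\chi_k\lessapprox(k/n)\chi_n\quad(k\le n).
\]

\begin{Lem}\label{lem:regular}
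Let $Q=\Lambda_k(z)$ with $1\le k\le N^3$, let $z,v\in\Lambda_{N^3}$, and put $j:=|v-z|$. If $j\ge4k$, then
\begin{equation}\label{eq:box}
\tau(v,Q)\lessapprox\theta_k\tau_j/\tau_k .
\end{equation}
Outside an event of negligible probability, every branch $\gamma$ from $0$ ending in $\Lambda_N$ satisfies, for all such $Q$ and $v$,
\begin{equation}\label{eq:regular}
\sum_{w\in Q}\tau(w,\gamma)^2\lessapprox\chi_k,\qquad\text{and}\qquad\tau(v,\gamma\cap Q)\lessapprox\tau_j/\sqrt{\tau_k}\quad\text{if }j\ge4k .
\end{equation}
\end{Lem}

We call a path \emph{regular} if it satisfies \eqref{eq:regular}.

\begin{proof}
Apply Corollary~\ref{cor:SL} with source $v$ and $S=D\setminus\Lambda_{2k}(z)$, taking for $\varepsilon$ a small enough power of $N$. Testing \eqref{eq:SLa} at a point of norm $2N^{C_0}$ shows that the total mass is $\lessapprox1$. Hence $\partial D$ contributes negligibly to \eqref{eq:SLb} when $T\subset Q$. Let $H$ be the part of the measure adjacent to $\Lambda_{2k}(z)$, and let $|H|$ be its mass. Testing \eqref{eq:SLa} at $z$ and on the support of $H$ gives
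\[
|H|\lessapprox\tau_j/\tau_k,\qquad\sum_wH(w)\tau(w,\cdot)\lessapprox\tau_j\ \text{ on the support of }H .
\]
The first bound and \eqref{eq:SLb} imply \eqref{eq:box}.

Now apply Lemma~\ref{lem:tail} with $i=\lceil L^2\rceil$ to $f=\one_Q/(L^C\chi_k)$ and to $f=H/(L^C\tau_j)$. Take a union bound over $Q$, $v$ and the endpoint of $\gamma$. The first choice of $f$ gives the first part of \eqref{eq:regular}. The second gives $\sum_wH(w)\tau(w,\gamma)^2\lessapprox\tau_j$. By \eqref{eq:SLb} and the Cauchy--Schwarz inequality, $\tau(v,\gamma\cap Q)\lessapprox\sqrt{|H|\tau_j}$.
\end{proof}

\section{An upper bound on the one-arm probability}\label{sec:arm}

\begin{Prop}\label{prop:arm}
There exists $C_1=C_1(d)$ such that, if $1\le r\le n\le N$ and $\tau_n\le L^{-C_1}\tau_r$, then
\[
\theta_n\lessapprox\sqrt{\nabla_r^*}\big/\chi_r .
\]
\end{Prop}

\begin{proof}
Let $\delta$ be a negative power of $L$, to be chosen small. Let $r_1$ be the first scale with $\tau_{r_1}\le\delta^2\tau_r$, and let $r_2$ be the first scale with $\tau_{r_2}\le\delta\tau_{r_1}$. By Theorem~\ref{thm:reg}, $r_1\ge10r$ and $r_2\ge10r_1$. If $C_1$ is chosen large after $\delta$, we also have $r_2\le n/L^2$.

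Let $y_0:=4r_2e_1$, let $\nu$ be uniform on $\Lambda_r(y_0)$, and put
\[
B(\gamma):=\sum_{v\in\Lambda_{2r}}\tau(v,\gamma)^2 .
\]
Consider the regular paths from $0$ stopped at their first visit to $\partial\Lambda_{r_1}$. Let $\cS_0$ consist of those with $B(\gamma)\le\delta\chi_r$, and let $\cS_1$ consist of the others. We show that paths in $\cS_0$ are rarely continued, and that paths in $\cS_1$ are rare because they are easy to hit.

\medskip\noindent\textbf{Step 1: lines to distant points have large $B$.} With $\lambda:=4\delta\chi_r$, we claim that
\begin{equation}\label{eq:step1}
\sum_y\nu(y)\P[B(\Gamma_y)\le\lambda]\lessapprox\sqrt\delta\,\tau_{r_2}.
\end{equation}
For the proof, run the search from $y_0$. Let $B'$ be defined like $B$, with $\Lambda_r$ in place of $\Lambda_{2r}$, and let $F_v:=\one\{B'(\Gamma_v)\le\lambda\}$. By translation invariance and Lemma~\ref{lem:line}(c), the term $y=y_0-v$ in \eqref{eq:step1} is at most $\nu(y)\E[F_v]$.

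Fix $b\in\Lambda_r$, and let $\beta$ be the longest, possibly empty, prefix of $\Gamma_b$ with $B'(\beta)\le\lambda$. At time $v\wedge b$, the event $\{F_v=1\}$ requires unrevealed edges to join $v$ to $\beta$. Its conditional probability is thus at most $\tau(v,\beta)$. By \eqref{eq:switch} and Lemma~\ref{lem:line}(a),
\[
\sum_{v\in\Lambda_r}\E[F_v]\tau(v,b)\le\E\Big[\sum_{v\in\Lambda_r}\tau(v,\beta)\tau(v,\Gamma_b)\Big]\le\sqrt\lambda\;\E\big[\sqrt{B'(\Gamma_b)}\,\big]\lessapprox\tau_{r_2}\sqrt{\lambda\chi_r}.
\]
The last step uses the Cauchy--Schwarz inequality and \eqref{eq:R}. Summing over $b\in\Lambda_r$ gives $\chi_r\sum_v\E[F_v]\lessapprox r^d\tau_{r_2}\sqrt{\lambda\chi_r}$, which proves \eqref{eq:step1}.

\medskip\noindent\textbf{Step 2: the weight of $\cS_0$.} We return to the search from $0$. Suppose that $\Gamma_y\succeq\gamma\in\cS_0$ and $B(\Gamma_y)>\lambda$. By the triangle inequality,
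\[
\sum_{v\in\Lambda_{2r}}\big(\tau(v,\Gamma_y)-\tau(v,\gamma^-)\big)^2\ge\delta\chi_r .
\]
For $v\in\Lambda_{2r}$, apply \eqref{eq:path} with target $v$, $A=\partial\Lambda_{r_1}$ and the Dirac mass at $2r_1e_1$. It gives $\P[\Gamma_v\text{ meets }\partial\Lambda_{r_1}]\lessapprox\tau_{r_1}$. By \eqref{eq:R2} and Markov's inequality, the event above has probability $\lessapprox r^d\tau_{r_1}\tau_{r_2}/(\delta\chi_r)\le\delta\tau_{r_2}$. Together with \eqref{eq:step1},
\begin{equation}\label{eq:step2}
\mathsf u(\cS_0)\lessapprox\sqrt\delta\,\tau_{r_2}.
\end{equation}

\medskip\noindent\textbf{Step 3: the weight of $\cS_1$.} We use a second moment argument along the path (compare \cite{Feng,GLZ}). For $\gamma=(z_0,\dots,z_s)\in\cS_1$, define a measure of mass $B(\gamma)$ by
\[
\mu(z_i):=\sum_{v\in\Lambda_{2r}}\tau(v,\gamma)\,\P\big[v\lr z_i,\ v\not\lr\{z_0,\dots,z_{i-1}\}\big].
\]
For $Q=\Lambda_k(z)$ with $z\in\gamma$, we have $\mu(Q)\le\sum_{v\in\Lambda_{2r}}\tau(v,\gamma)\tau(v,\gamma\cap Q)$. By \eqref{eq:regular}, the points with $|v-z|<4k$ contribute $\lessapprox\chi_{\min(k,r)}\le\sqrt{\nabla_r^*/\tau_k}$. For $j\ge4k$ and $j':=\min(j,r)$, by \eqref{eq:regular} and the Cauchy--Schwarz inequality, the points with $j\le|v-z|<2j$ contribute
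\[
\lessapprox\frac{\tau_j}{\sqrt{\tau_k}}\,(j')^d\sqrt{\tau_{j'}}\le\sqrt{\nabla_r^*/\tau_k}.
\]
Summing over dyadic $j$, and then over dyadic $k$, we get $\sum_{z'}\mu(z')\sqrt{\tau(z,z')}\lessapprox\sqrt{\nabla_r^*}$ for all $z\in\gamma$. By (I3),
\[
\E[\mu(\cC(y_0))^2]\lessapprox\tau_{r_2}B(\gamma)\sqrt{\nabla_r^*},\qquad\text{while}\qquad\E[\mu(\cC(y_0))]\approx\tau_{r_2}B(\gamma).
\]
Hence $\tau(y_0,\gamma)\gtrapprox\delta\chi_r\tau_{r_2}/\sqrt{\nabla_r^*}$. For any target $T$, Lemma~\ref{lem:line}(a) gives $\E[\tau(y_0,\Gamma_T)]\le3\tau(0,y_0)$. Therefore
\begin{equation}\label{eq:step3}
\mathsf h(\cS_1)\lessapprox\delta^{-1}\sqrt{\nabla_r^*}\big/\chi_r .
\end{equation}

\medskip\noindent\textbf{Step 4: recursion.} Let $T=\partial\Lambda_R$ with $R>r_2$, and let $A=\partial\Lambda_{r_2}$. On $A$ we have $h\le\theta_{R-r_2}$ and $u\approx\tau_{r_2}$. For $v\in A$ and $\gamma\in\cS_0$, \eqref{eq:Gl} and \eqref{eq:regular} give
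\[
\fa_v(\gamma)\lessapprox\tau_{r_2}\sqrt{\tau_{r_2}/\tau_{r_1}}\le\sqrt\delta\,\tau_{r_2}.
\]
So \eqref{eq:hyppath} holds if $\delta$ is small. Combining \eqref{eq:path}, \eqref{eq:step2}, \eqref{eq:step3} and Lemma~\ref{lem:regular}, and absorbing negligible terms,
\[
\theta_R\le L^C\delta^{-1}\sqrt{\nabla_r^*}\big/\chi_r+L^C\sqrt\delta\;\theta_{R-r_2},
\]
where $C$ does not depend on $\delta$. Choose $\delta$ so that $L^C\sqrt\delta\le\frac12$, and iterate $\lfloor L^2\rfloor-1$ times from $R=n$.
\end{proof}

\section{Analysis of the weakly coupled scales}\label{sec:weak}

\begin{Prop}\label{prop:growth}
There exists $C_2=C_2(d)$ such that the following holds. Let $1\le t\le N$ and $L^{C_2}\le K\le N$ be integers, and assume that $\nabla_t\le K^{-C_2}\nabla_t^*$. Then either $\chi_{s}\ge(s/t)^2\chi_t$ for some $s\in[2t,Kt]$, or
\[
\chi_{Kt}\gtrapprox K^2\chi_t .
\]
\end{Prop}

Put $n:=Kt$, $\zeta:=K^{-2d}$ and $t':=\lceil L^{C_3}\rceil t$. We choose $C_3$ large, and then $C_2$ much larger. If $\tau_{t'}\ge L^{-C_3}\tau_t$, the first alternative holds with $s=t'$. In the rest of this section we therefore assume that
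\begin{equation}\label{eq:drop}
\tau_{t'}\le L^{-C_3}\tau_t .
\end{equation}

\subsection{Lines are hard to hit}

For a path $\gamma$, let
\[
\xi(\gamma):=\max_{v\in\Lambda_{10n}}\tau\big(v,(\gamma\cap\Lambda_{10n})\setminus\Lambda_t(v)\big).
\]

\begin{Lem}\label{lem:thin}
Let $U\subset\Z^d$, and let $a,b\in U\cap\Lambda_{10n}$ satisfy $|a-b|\ge n/2$. The line $\Gamma$ from $a$ to $b$ in $U$ satisfies $\E[\xi(\Gamma)]\le\zeta^2\tau_n^{3/2}$.
\end{Lem}

\begin{proof}
Choose $r\le t$ with $\nabla_r=\nabla_t^*$, and let $w$ be the first scale with $\tau_w\le L^{-C_1}\tau_r$. Since $\tau_t^3\le K^{-C_2}\tau_r^3$, we have $w\le t/10$. Also $\tau_w\approx\tau_r$, so that $\nabla_w\gtrapprox\nabla_t^*$. Proposition~\ref{prop:arm} gives $\theta_w\lessapprox\sqrt{\tau_w}$. Hence, by \eqref{eq:box},
\[
\tau(v,\Lambda_w(z))\lessapprox\tau_{|v-z|}/\sqrt{\tau_w}\qquad\text{if }|v-z|\ge4w .
\]
Cover $\Lambda_{10n}$ by a tiling with boxes $Q$ of radius $w$. The line meets $Q$ with probability at most $\tau(a,Q)\tau(Q,b)$, by the BK inequality. For the $O(1)$ boxes centred within $4w$ of $a$ or $b$, use the bound $\tau(a,b)$ instead. The expected number of boxes met is thus $\lessapprox\tau_n\chi_n/\chi_w$. Each adds $\lessapprox\tau_t/\sqrt{\tau_w}$ to $\xi$. We conclude that
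\[
\E[\xi(\Gamma)]\lessapprox\frac{\tau_n\chi_n\tau_t}{\sqrt{\nabla_w}}\le\tau_n^{3/2}K^d\sqrt{\nabla_t/\nabla_w},
\]
which suffices if $C_2$ is large.
\end{proof}

\subsection{Half-space arms}

The next lemma is a version of the bound $\varphi_{p_c}(S)\ge1$ in which $t$ is the unit of length.

\begin{Lem}\label{lem:half}
Let $2t\le i\le3t$ and $\mathbb H:=(\{z_1\le-i\}\cup\Lambda_{t'})\cap\Lambda_{6n}$. Then
\[
\sum_{a\in\Lambda_{3n}:\ a_1\le-n}\tau_{\mathbb H}(a,0)\gtrapprox K\chi_t .
\]
\end{Lem}

\begin{proof}
Run the search from $0$, and let $y:=10ne_1$. Call $\gamma$ \emph{thin} if $\xi(\gamma)\le\zeta\sqrt{\tau_n}$. Prefixes of thin paths are thin. By Lemma~\ref{lem:thin}, $\P[\Gamma_y\text{ is thin}]\ge\frac12\tau(0,y)$.

Fix $j\in[n,2n]$. For $x\in\partial\Lambda_{j+t+i}$, let $P_x$ be the probability that $\Gamma_y$ is thin and first visits $\partial\Lambda_j$ inside $\Lambda_{5t}(x)$. Each point of $\partial\Lambda_j$ is counted for at least $t^{d-1}$ values of $x$, so
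\begin{equation}\label{eq:Px}
\sum_xP_x\gtrapprox t^{d-1}\tau_n .
\end{equation}

Apply Proposition~\ref{prop:path} with target $y$, $\nu=\delta_x$, $A=\partial\Lambda_j\cap\Lambda_{5t}(x)$ and $m\approx\tau_n/\tau_t$. Let $\cS'$ be the family of thin paths of $\cS$ contained in $\Lambda_j$. Let $p_y$ and $p_x$ be the probabilities that $\Gamma_y$ and $\Gamma_x$, respectively, have a prefix in $\cS'$. Up to negligible errors, (ii) and (i) give
\[
p_y\ge P_x,\qquad p_x\gtrapprox(\tau_t/\tau_n)\,p_y .
\]

We now exchange the roles of $x$ and $y$. Let $U_x:=\Lambda_{j+t}\cup\Lambda_{t'}(x)$, and let $A'$ be its outer vertex boundary. For $v\in A'$ we have $\tau(v,x)\le\tau_{t'}$ and $\tau(v,y)\approx\tau_n$. If $\gamma\in\cS'$, then both $\tau(v,\gamma)$ and $\tau(y,\gamma)$ are at most $\zeta\sqrt{\tau_n}$. By \eqref{eq:Gl}, condition \eqref{eq:hyppath} thus holds on $A'$ with target $x$, $\nu=\delta_y$, $\cS_0=\cS'$ and $m\approx\tau_{t'}/\tau_n$. By \eqref{eq:path},
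\[
\P[\Gamma_x\text{ has a prefix in $\cS'$ and leaves }U_x]\lessapprox(\tau_{t'}/\tau_n)\,p_y+\text{negligible}.
\]
Subtract this from $p_x$ and use \eqref{eq:drop}. If $C_3$ is large, we get $\tau_{U_x}(0,x)\gtrapprox(\tau_t/\tau_n)P_x$, up to a negligible error. With \eqref{eq:Px}, this gives $\sum_x\tau_{U_x}(0,x)\gtrapprox t^{d-1}\tau_t$.

By symmetry we may restrict the sum to the points with $x_1=|x|$. For these, $U_x-x\subset\mathbb H$. Set $a=-x$ and sum over $j$.
\end{proof}

\subsection{Gluing two arms}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Order the points $z\in\Lambda_n\cap(10t'\Z)^d$ lexicographically, and put
\[
U_z:=\Lambda_{10n}\cap\Big(\{x_1\le z_1\}\cup\bigcup_{z'<z}\Lambda_{4t'}(z')\Big),\qquad U'_z:=U_z\cup\Lambda_{4t'}(z),
\]
\[
Q_z:=\{v\in\Lambda_{3t}(z):v_1\ge z_1+2t\},\qquad X_z:=\{a\in\Lambda_{5n}:a_1\le z_1-n/2\}.
\]
Then $U_z'\subset U_{z''}$ whenever $z<z''$, and $Q_z$ is at distance at least $2t$ from $U_z$. Fix $z$ and drop it from the notation. By Lemma~\ref{lem:half},
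\begin{equation}\label{eq:arms}
\sum_{a\in X}\tau_{U'}(a,v)\gtrapprox K\chi_t\qquad\text{for every }v\in Q .
\end{equation}

Fix $a,b\in X$ and reveal the cluster $\cK$ of $a$ in $U$. In $U'$, delete the revealed closed edges and contract $\cK$. Let $\tilde\tau$ be the two-point function of the resulting graph, and set
\[
\psi(v):=\tilde\tau(a,v),\qquad\lambda:=\zeta\sqrt{\tau_n},\qquad W:=\{v\in Q:\psi(v)\le\lambda\}.
\]
By the BK inequality, $\tilde\tau(v,v')\le\tau(v,v')+\psi(v)\psi(v')$. Hence $\sum_{v'\in W}\tilde\tau(v,v')\lessapprox\chi_t$ for $v\in W$. Apply the upper bound in \eqref{eq:R} in this graph, followed by Lemma~\ref{lem:tail} with $f=\one_W/(L^C\chi_t)$. We obtain
\[
\sum_{v\in W}\psi(v)\,\tau_{U'\setminus\cK}(v,b)\lessapprox\chi_t\,\tilde\tau(a,b)\one\{b\notin\cK\}+\text{negligible},
\]
where the indicator appears because the left-hand side vanishes when $b\in\cK$. Taking expectations,
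\begin{equation}\label{eq:glue}
\sum_{v\in Q}\E\big[\psi(v)\one\{\psi(v)\le\lambda\}\,\tau_{U'\setminus\cK}(v,b)\big]\lessapprox\chi_t\big(\tau_{U'}(a,b)-\tau_U(a,b)\big)+\text{negligible}.
\end{equation}
Since $\E[\psi(v)]=\tau_{U'}(a,v)$, each term on the left is at least
\begin{equation}\label{eq:errors}
\tau_{U'}(a,v)\tau_{U'}(v,b)-\lambda^{-1}\E[\psi(v)^2]\,\tau(v,b)-\lambda\,\E\big[\tau_{U'}(v,b)-\tau_{U'\setminus\cK}(v,b)\big].
\end{equation}

We bound the two errors. Let $\Psi$ be the conditional probability of $\{a\lr v\text{ in }U'\}$ given all the edges inside $U$. It is increasing, and $\E[\psi(v)^2]\le\E[\Psi^2]=\E[\Psi;\,a\lr v\text{ in }U']$. Let $\Gamma$ be the line from $a$ to $v$ in $U'$. By the domination in Lemma~\ref{lem:line}(a), $\E[\Psi\mid\Gamma]\le\tau(v,\Gamma\cap U)\le\xi(\Gamma)$. So Lemma~\ref{lem:thin} gives $\E[\psi(v)^2]\le\zeta^2\tau_n^{3/2}$, and the first error is $\lessapprox\zeta\tau_n^2$.

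The last expectation in \eqref{eq:errors} increases if $\cK$ is replaced by the cluster of $a$ in $U'$. It then equals $\P[v\lr a\text{ and }v\lr b\text{ in }U']$. By (I3), the second error is $\lessapprox\zeta\tau_n^{3/2}\sqrt{\tau(a,b)}$.

Summed over $a,b\in X$, the two errors are $\lessapprox\zeta\chi_n^2\le\chi_t^2$. By \eqref{eq:arms}, the main term sums to $\gtrapprox K^2\chi_t^2$. Hence \eqref{eq:glue} becomes
\[
t^dK^2\chi_t\lessapprox\sum_{a,b\in\Lambda_{5n}}\big(\tau_{U'_z}(a,b)-\tau_{U_z}(a,b)\big).
\]
Finally, sum over the $\approx K^d$ values of $z$. Since the domains are nested, the right-hand sides add up to at most $\sum_{a,b\in\Lambda_{5n}}\tau(a,b)\lessapprox n^d\chi_n$. Thus $K^2\chi_t\lessapprox\chi_n$.
\end{proof}

\section{Derivation of hyperscaling}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n=N$ is large. The constant in $\mathcal E=\mathcal E(N)$ may change from line to line. We first prove that
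\begin{equation}\label{eq:mono}
\nabla_s\ge\mathcal E^{-1}\nabla_k\qquad\text{for all }1\le k\le s\le N .
\end{equation}
Recall that $\nabla_t=\chi_t^3/t^d$. As $d\le6$, the first alternative of Proposition~\ref{prop:growth} gives a scale in $[2t,Kt]$ at which $\nabla$ is at least $\nabla_t$. The second gives
\[
\nabla_{Kt}\ge L^{-C}K^{6-d}\,\nabla_t,
\]
with $C$ independent of $K$. Start from $t_0:=k$. If $\nabla_{t_i}>K^{-C_2}\nabla_k$, let $t_{i+1}:=t_i+1$. Otherwise, let $t_{i+1}$ be the scale supplied by Proposition~\ref{prop:growth}. By Theorem~\ref{thm:reg}, $\nabla_s\gtrapprox K^{-d}\nabla_{t_i}$ for $t_i\le s\le t_{i+1}$.

If $d\le5$, take for $K$ a large power of $L$, rounded to an integer. Then $\nabla$ does not decrease in any step of the second kind, and \eqref{eq:mono} follows. If $d=6$, we lose a factor $L^C$ at most $1+\log N/\log K$ times, so that
\[
\nabla_s\ge K^{-C}L^{-C\log N/\log K}\,\nabla_k .
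\]
The choice $K=\lceil\exp\sqrt{\log N\log\log N}\,\rceil$ gives \eqref{eq:mono}.

Let $s\le N$, and let $r$ be the largest scale with $\tau_s\le L^{-C_1}\tau_r$. If there is none, then $\tau_s\approx1$ and $\theta_s\lessapprox\sqrt{\tau_s}$ trivially. Otherwise $\tau_r\approx\tau_s$, and Proposition~\ref{prop:arm} together with \eqref{eq:mono} gives
\[
\theta_s\le\mathcal E\sqrt{\nabla_r}/\chi_r=\mathcal E\sqrt{\tau_r}.
\]
Conversely, $\tau_s\lessapprox\tau_{2s+1}\le\theta_s^2$ by independence. Thus $\mathcal E^{-1}\tau_s\le\theta_s^2\le\mathcal E\tau_s$ for all $s\le N$. With Theorem~\ref{thm:reg} this proves \eqref{eq:hyp}, and \eqref{eq:d3} is then a rewriting of \eqref{eq:mono}.

The lower bound in \eqref{eq:QM} is the BK inequality. For the upper bound we may assume that $k\le n/8$, by \eqref{eq:d3}. Contract $\Lambda_k$ to a vertex $o$, and apply Theorem~\ref{thm:MP} with $S=\Lambda_{\lfloor n/2\rfloor}$, $T=\partial\Lambda_n$ and $\nu=\delta_{ne_1}$. On $\partial S$ we have $h\le\theta_{\lfloor n/4\rfloor}$ and $u\gtrapprox\tau_n$. By \eqref{eq:box}, $\tau_n\lessapprox u(o)\lessapprox\theta_k\tau_n/\tau_k$. Therefore
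\[
\P[\Lambda_k\lr\partial\Lambda_n]\lessapprox\frac{\theta_k\,\theta_{\lfloor n/4\rfloor}}{\tau_k}\le\mathcal E\,\frac{\theta_n}{\theta_k}.\qedhere
\]
\end{proof}

\end{document}
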